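\documentclass[reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title[Deforming three manifolds with positive $Q$ curvature]{Deforming three manifolds with positive scalar and $Q$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on a compact three manifold the gradient flow of the total $Q$ curvature, started at any metric with positive scalar curvature and nonnegative total $Q$ curvature, exists for all time and converges exponentially to a metric of constant positive sectional curvature. As a consequence, the space of metrics with positive scalar and $Q$ curvature is either empty or contractible. The main steps are an $L^2$ curvature estimate derived from the Green's function of the Paneitz operator and a rigidity theorem for critical metrics.
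\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

In dimension four, positivity of the scalar curvature and of the total $Q$ curvature has strong geometric consequences (\cite{CGY}). In dimension three, Hang and Yang \cite{HY2} showed that the value of the Paneitz Green's function at its pole is stationary at the standard sphere, with negative second variation in every direction which is not generated by conformal changes and diffeomorphisms. This local result motivated their study of metrics with positive scalar and $Q$ curvature in \cite{HY3,HY4}. Here we determine the global structure of this set of metrics: the gradient flow of the total $Q$ curvature carries every one of them to a round metric, and the set is contractible.

Throughout, $M$ is a smooth compact connected three manifold without boundary. A metric is called round if it has constant positive sectional curvature. Given a metric $g$ with Ricci curvature $Rc$, scalar curvature $R$ and measure $\mu$, its $Q$ curvature (\cite{Br}) is
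\begin{equation}\label{defQ}
Q=-\frac14\Delta R-2|Rc|^2+\frac{23}{32}R^2 .
\end{equation}
The Paneitz operator $P$ is the self adjoint operator associated with the form
\begin{equation}\label{defE}
E(u,v)=\int_M\Big(\Delta u\Delta v-4Rc(\nabla u,\nabla v)+\frac54R\nabla u\cdot\nabla v-\frac12Quv\Big)d\mu
\end{equation}
on $H^2(M)$. We put $E(u)=E(u,u)$. If $\rho$ is smooth and positive, then
\begin{equation}\label{cov}
E_{\rho^{-4}g}(u,v)=E_g(\rho u,\rho v),\qquad Q_{\rho^{-4}g}=-2\rho^7P_g\rho .
\end{equation}

Let $[g]$ be the conformal class of $g$ and $Y(g)$ its Yamabe invariant. Following \cite{HY4}, let
\begin{equation}\label{defM}
\cM=\{g:\ Y(g)>0\text{ and }[g]\text{ contains a metric with }Q>0\}.
\end{equation}
All spaces of metrics carry the $C^\infty$ topology. By \cite{HY3,HY4}, for $g\in\cM$ the Green's function of $P$ is negative off the diagonal and $[g]$ contains a metric of constant $Q$ curvature. The results on the Sobolev inequality in those papers are obtained by deformation, one path component of $\cM$ at a time, and the components themselves are not determined. For positive scalar curvature the corresponding question was answered by Marques \cite{M} and Bamler and Kleiner \cite{BK2} with the Ricci flow. We know of no reason for the Ricci flow to preserve $\cM$, and we use a fourth order flow instead.

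Consider the functional
\begin{equation}\label{defF}
F(g)=E_g(1)=-\frac12\int_MQ\,d\mu=\int_M\Big(|Rc|^2-\frac{23}{64}R^2\Big)d\mu .
\end{equation}
Its $L^2$ gradient is (see the appendix)
\begin{equation}\label{defG}
\begin{split}
\cG={}&-\Delta Rc+\frac9{32}D^2R+\frac7{32}\Delta R\cdot g\\
&+4Rc^2-\frac{73}{32}R\cdot Rc+\Big(\frac{105}{128}R^2-\frac32|Rc|^2\Big)g ,
\end{split}
\end{equation}
and $\tr\cG=Q/4$. With a bar denoting the average over $M$, the volume preserving gradient flow is
\begin{equation}\label{flow}
\partial_tg=-\cS,\qquad \cS=\cG-\frac{\overline Q}{12}g .
\end{equation}
It increases $\int_MQ\,d\mu$, and in general it changes the conformal class.

\begin{theorem}\label{thm1}
Let $g_0$ be a metric on $M$ with
\begin{equation}\label{hyp}
R>0,\qquad \int_MQ\,d\mu\geq0 .
\end{equation}
Then the solution of \eqref{flow} with $g(0)=g_0$ exists for all $t\ge0$ and converges exponentially, in every $C^k$ norm, to a round metric. The same is true if $g_0\in\cM$ and $\int_MQ\,d\mu>0$.
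\end{theorem}

Neither condition in \eqref{hyp} can be omitted. A hyperbolic metric is stationary and has $Q>0$. On $S^3$ there is a stationary Berger metric which has positive sectional curvature and is not round (see the appendix). Moreover $0$ cannot be replaced by any negative lower bound for $\mu(M)^{1/3}\int_MQ\,d\mu$ independent of $M$: on $S^2\times S^1$ this quantity tends to $0$ as the circle shrinks.

Let $\cR$ be the set of round metrics on $M$, and let
\[
\cM_1=\Big\{g:R>0,\ \int_MQ\,d\mu>0\Big\},\qquad \cM_2=\{g:R>0,\ Q>0\}.
\]
We will see that $\cM_2=\{g:Y(g)>0,\ Q>0\}$.

\begin{theorem}\label{thm2}
We have $\cR\subset\cM_2\subset\cM_1\subset\cM$, and $\cR$ is a strong deformation retract of each of $\cM_2$, $\cM_1$ and $\cM$. Hence these three spaces are contractible if $M$ is diffeomorphic to a spherical space form, and empty otherwise.
\end{theorem}

The last sentence uses the generalized Smale conjecture, proved in \cite{Ht,BK1,BK2}, in the form that $\cR$ is contractible when it is not empty. The limit of the flow is identified by the following rigidity statement.

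\begin{theorem}\label{thm3}
If $g$ is a critical point of $\int_MQ\,d\mu$ among metrics of fixed volume and satisfies \eqref{hyp}, then $g$ is round.
\end{theorem}

Let us compare with earlier work. Catino and Djadli \cite{CD} and Ge, Lin and Wang \cite{GLW} showed that a metric with $R>0$ and $\int_M|Rc|^2d\mu<\frac38\int_MR^2d\mu$ is conformal to one with positive Ricci curvature. So the diffeomorphism type of $M$ under \eqref{hyp} is already known from their work and Hamilton's theorem \cite{H1}, but that deformation gives no control of $Q$. For gradient flows of quadratic curvature functionals, Streets \cite{S} and Bour \cite{Bo} proved convergence results on four manifolds under upper bounds on the energy. The three dimensional result in \cite{Bo} concerns functionals which dominate $\int_M|Rc|^2d\mu$, and it assumes a positive lower bound for $Y$ along the whole flow. The tensor $\cG$ is essentially the one studied by Lin and Yuan \cite{LY}; see also the recent preprint \cite{CKY} on a geometric flow associated to $Q$. We claim no novelty for the equation \eqref{flow} itself. Theorem \ref{thm3} is in the spirit of the theorem of Gursky and Viaclovsky \cite{GV1}, where $\frac{23}{64}$ is replaced by $\frac38$ and the trace of the Euler--Lagrange equation is algebraic in the curvature. For other coefficients see \cite{C,GV2}.

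The functional $F$ is indefinite, so its decrease gives no direct bound on the curvature, and \eqref{flow} has no maximum principle. Our main estimate says that for $g\in\cM$ of unit volume, a positive lower bound for $\int_MQ\,d\mu$ controls $\int_M|Rc|^2d\mu$ and a Sobolev constant, and keeps $g$ away from the boundary of $\cM$. No sign is required of the scalar or $Q$ curvature of $g$ itself.

Section \ref{sec2} treats a fixed conformal class and proves $\cM_1\subset\cM$. The main estimate is in section \ref{sec3}. In section \ref{sec4} we prove Theorem \ref{thm3} and a gradient inequality near $\cR$. Theorems \ref{thm1} and \ref{thm2} are proved in sections \ref{sec5} and \ref{sec6}. Variation formulas and short time existence are left to the appendix.

\section{Preparations in a conformal class}\label{sec2}

We write $J=R/4$, $Z=Rc-\frac R3g$ and $\|\cdot\|_p$ for the $L^p$ norm. Then
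\begin{gather}
Q=-\Delta J-2|Z|^2+\frac56J^2,\label{QJ}\\
E(u)=\int_M\Big((\Delta u)^2-4Z(\nabla u,\nabla u)-\frac13J|\nabla u|^2-\frac12Qu^2\Big)d\mu .\label{EJ}
\end{gather}
Let $L=-8\Delta+R$ be the conformal Laplacian. For $u>0$ put
\begin{equation}\label{defj}
j(u)=\frac18u^2L(u^{-1})=\Delta u-\frac{2|\nabla u|^2}{u}+\frac12Ju .
\end{equation}
This expression is concave in $u$, and $\widetilde g=u^{-4}g$ satisfies
\begin{equation}\label{Rj}
\widetilde R=8u^3j(u),\qquad\int_M\widetilde R^2d\widetilde\mu=64\int_Mj(u)^2d\mu .
\end{equation}

Assume $Y(g)>0$. The Green's function $G_L(p,q)$ of $L$ is positive and comparable to $d(p,q)^{-1}$ (see \cite{LP}). Put
\[
H(p,q)=H_p(q)=\frac1{256\pi^2G_L(p,q)} .
\]
We use two results of Hang and Yang \cite[Propositions 2.1 and 1.2]{HY4}. First, $H_p\in H^2(M)$ and
\begin{equation}\label{PH}
PH_p=-\delta_p+\Gamma_p,\qquad 0\le\Gamma_p=H_p\big|Rc_{G_{L,p}^4g}\big|_g^2\in L^1(M).
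\end{equation}
Second, if $[g]$ contains a metric with $Q\ge0$, $Q\not\equiv0$, then $\ker P=0$ and the Green's function $G_P$ of $P$ satisfies
\begin{equation}\label{KH}
K:=-G_P\geq H .
\end{equation}
(Both sides of \eqref{KH} transform in the same way under a conformal change.) We write $K_p=K(p,\cdot)\in H^2(M)$ and $Kf(p)=\int_MK_pf\,d\mu$. Thus $P(Kf)=-f$ and $E(K_p,v)=-v(p)$.

The next lemma adapts to dimension three an idea of Li \cite{Li} for dimension at least five; see also \cite{Hg}.

\begin{lemma}\label{lemR}
If $Y(g)>0$, $Q\ge0$ and $Q\not\equiv0$, then $R>0$.
\end{lemma}

\begin{proof}
Testing \eqref{PH} with $1$ gives
\[
\int_M\Gamma_p\,d\mu=1-\frac12\int_MQH_p\,d\mu\le\alpha<1
\]
with $\alpha$ independent of $p$. So the positivity preserving operator $Tf=\int_M\Gamma_pf(p)d\mu(p)$ has norm at most $\alpha$ on $L^1(M)$. Let $f=\sum_{k\ge0}T^k(Q/2)\ge0$ and $w=\int_MH_pf(p)d\mu(p)$. As distributions, $Pw=-f+Tf=-Q/2=P1$. Hence $w=1$.

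Since $j(H_p)=0$ away from $p$ and $H_p\in H^2(M)$, we have $\Delta H_p+\frac12JH_p\ge0$ on $M$ as distributions. Integration against $f(p)d\mu(p)$ gives $\Delta w+\frac12Jw\geq0$, that is $J\ge0$. Finally $-\Delta J+\frac56J^2=Q+2|Z|^2$ is nonnegative and not identically zero. As in \cite{GM}, the strong maximum principle gives $J>0$.
\end{proof}

The first inequality below is related to the upper bounds for the total $\sigma_2$ curvature in \cite{GLW,GW}.

\begin{lemma}\label{lemtwo}
Let $u,\varphi$ be positive smooth functions with $j(u)\ge0$ and $L\varphi\ge0$. Then
\begin{align}
\int_Mj(u)^2d\mu&\le E(u)+\frac1{24}\int_M\Big(\frac{L\varphi}\varphi\Big)^2u^2d\mu,\label{ineqa}\\
-E(u,\varphi^{-1})&\le\frac1{24}\int_M\frac{(L\varphi)^2}{\varphi^3}u\,d\mu .\label{ineqb}
\end{align}
\end{lemma}

\begin{proof}
Every term is unchanged when $(g,u,\varphi)$ is replaced by $(\varphi^4g,u\varphi,1)$. So we may assume $\varphi=1$ and $J\ge0$. Put $X=|\nabla u|^2/u$. By \eqref{QJ}, \eqref{EJ} and integration by parts,
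\[
E(u)=\int_M\Big((j(u)+2X)^2-4Z(\nabla u,\nabla u)+|Z|^2u^2+\frac23J|\nabla u|^2-\frac23J^2u^2\Big)d\mu .
\]
The integrand is at least $j(u)^2+(2X-|Z|u)^2-\frac23J^2u^2$. Since $\frac23J^2=\frac1{24}R^2$, this proves \eqref{ineqa}. Next, $j(u)\geq0$ gives $-\Delta u\le\frac12Ju$, so
\[
-E(u,1)=\frac12\int_MQu\,d\mu\le\frac12\int_M\Big(-J\Delta u+\frac56J^2u\Big)d\mu\le\frac23\int_MJ^2u\,d\mu .
\]
This is \eqref{ineqb}.
\end{proof}

For $p\in M$ and small $\varepsilon>0$, choose a smooth function $f_\varepsilon$ supported in $B_\varepsilon(p)$ with $0\le f_\varepsilon\le\varepsilon^{-3}$ and $f_\varepsilon=\varepsilon^{-3}$ on $B_{\varepsilon/2}(p)$. When $Y(g)>0$, the bounds for $G_L$ give
\begin{equation}\label{feps}
L^{-1}f_\varepsilon(q)\ge\frac c\varepsilon,\qquad\int_MH_qf_\varepsilon\,d\mu\ge c\,\varepsilon\qquad\text{for }q\in B_\varepsilon(p),
\end{equation}
where $c>0$ does not depend on $\varepsilon$. If $u\in H^2(M)$ and $u(p)=0$, Morrey's inequality gives
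\begin{equation}\label{morrey}
\sup_{B_\varepsilon(p)}u^2\le C\varepsilon\|\nabla u\|^2_{L^6(B_\varepsilon(p))}=o(\varepsilon).
\end{equation}

\begin{proposition}\label{propconf}
If $R>0$ and $\int_MQ\,d\mu>0$, then $g\in\cM$.
\end{proposition}

\begin{proof}
Recall that $H^2(M)$ is a Banach algebra, compactly embedded in $C(M)$. Let
\[
\mathcal A=\{u\in H^2(M):u>0,\ L(u^{-1})\ge0\},\qquad\lambda=\inf_{u\in\mathcal A}\frac{E(u)}{\|u\|_2^2}.
\]
Since $1\in\mathcal A$, we have $\lambda<0$. By G\aa rding's inequality $\lambda$ is finite, and a minimizing sequence $u_i$ with $\|u_i\|_2=1$ is bounded in $H^2$. We may assume that it converges weakly in $H^2$ and uniformly to some $u\ge0$.

We first show $u>0$. Smooth elements are dense in $\mathcal A$, as one sees by approximating $L(v^{-1})$, for $v\in\mathcal A$, by smooth nonnegative functions in $L^2$. So \eqref{ineqa} applies to $u_i$. Taking $\varphi=L^{-1}f_\varepsilon$ and letting $i\to\infty$, we get from \eqref{feps}
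\[
-\lambda\le C\varepsilon^{-4}\int_{B_\varepsilon(p)}u^2d\mu .
\]
By \eqref{morrey} this excludes $u(p)=0$. Thus $u>0$ and $u_i^{-1}\rightharpoonup u^{-1}$ in $H^2$, so $u\in\mathcal A$ is a minimizer. Put $f=L(u^{-1})\geq0$.

Next we show that the constraint does not contribute to the Euler--Lagrange equation. Define $\theta\in L^2(M)$ by
\begin{equation}\label{theta}
\int_M\theta L\chi\,d\mu=-E(u,u^2\chi)+\lambda\int_Mu^3\chi\,d\mu\qquad\text{for all }\chi\in H^2(M).
\end{equation}
If $L\chi\ge0$, then $(u^{-1}+t\chi)^{-1}\in\mathcal A$ for $t\ge0$, and minimality shows that \eqref{theta} is nonnegative. For $\chi=u^{-1}$ it vanishes. Hence $\theta\ge0$ and $\theta f=0$.

Let $\widetilde g=u^{-4}g$. Its traceless Ricci tensor $\widetilde Z$ is the traceless part of $Z+2u^{-1}D^2u+2u^{-2}du\otimes du$, which lies in $L^2$. For smooth $\chi$,
\[
-E(u,u^2\chi)=\int_M\Big(\frac1{64}u^4fL\chi+\Big(\frac1{96}u^5f^2-u^3|\widetilde Z|_g^2\Big)\chi\Big)d\mu .
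\]
Indeed, for smooth positive $u$ this follows from \eqref{cov}, the covariance of $L$, and
\[
\widetilde Q=\frac1{32}\widetilde L\widetilde R+\frac1{48}\widetilde R^2-2|\widetilde Z|_{\widetilde g}^2,\qquad\widetilde R=u^5f .
\]
Both sides are continuous on positive functions in $H^2$, so it holds for our minimizer. Therefore $w=\theta-\frac1{64}u^4f$ satisfies
\[
Lw=\frac1{96}u^5f^2-u^3|\widetilde Z|_g^2+\lambda u^3\in L^1(M).
\]
We have $w_+=\theta$, and $f=0$ almost everywhere on $\{w>0\}$. Kato's inequality \cite{K} gives $L\theta\le1_{\{w>0\}}Lw\le0$. Testing with $1$ we get $\int_MR\theta\,d\mu\le0$, so $\theta=0$. Now \eqref{theta} says $Pu=\lambda u$. Hence $u$ is smooth and $\widetilde Q=-2\lambda u^8>0$.
\end{proof}

\section{A priori estimates from the total $Q$ curvature}\label{sec3}

The Bochner formula is a standard tool for positivity of the Paneitz operator (\cite{XY,GM}). We combine it with the inequality $Q\ge0$, tested against $|\nabla u|^2/J$.

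\begin{lemma}\label{lemcoer}
There is an absolute constant $c_0>0$ such that if $R>0$ and $Q\ge0$, then for all $u\in H^2(M)$,
\begin{equation}\label{coer}
E(u)+\frac12\int_MQu^2d\mu\ge c_0\int_M|D^2u|^2d\mu .
\end{equation}
\end{lemma}

\begin{proof}
We may assume $u$ is smooth. Put
\[
a=\frac{|\Delta u|}3,\qquad b=\sqrt{\frac23}\,\Big|D^2u-\frac{\Delta u}3g\Big|,\qquad z=\sqrt{\frac23}\,|Z| .
\]
Then $|D^2u|^2=3a^2+\frac32b^2$, and the operator norms of $D^2u$ and $Z$ are at most $a+b$ and $z$. By \eqref{QJ}, $-\Delta J\ge3z^2-\frac56J^2$. Hence
\begin{equation}\label{spec}
\begin{split}
\int_M\Big(\frac{3z^2}J-\frac56J\Big)|\nabla u|^2d\mu
&\le\int_M\Big(\frac{2D^2u(\nabla u,\nabla J)}J-\frac{|\nabla u|^2|\nabla J|^2}{J^2}\Big)d\mu\\
&\le\int_M(a+b)^2d\mu .
\end{split}
\end{equation}
The Bochner formula reads
\[
\int_M\Big(\frac32b^2-6a^2+Z(\nabla u,\nabla u)+\frac43J|\nabla u|^2\Big)d\mu=0 .
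\]
Adding $\frac{27}{20}$ times this identity to \eqref{EJ}, we see that the left side of \eqref{coer} equals
\[
\int_M\Big(\frac9{10}a^2+\frac{81}{40}b^2-\frac{53}{20}Z(\nabla u,\nabla u)+\frac{22}{15}J|\nabla u|^2\Big)d\mu .
\]
By \eqref{spec}, multiplied by $\frac{31}{50}$, this is at least
\[
\int_M\Big(\frac7{25}a^2-\frac{31}{25}ab+\frac{281}{200}b^2\Big)d\mu
+\int_M\Big(\frac{93}{50}z^2-\frac{53}{20}zJ+\frac{19}{20}J^2\Big)\frac{|\nabla u|^2}Jd\mu .
\]
The two quadratic forms have discriminants $-\frac9{250}$ and $-\frac{91}{2000}$, so both are positive definite.
\end{proof}

Let $g\in\cM$, let $f\ge0$ be smooth and not identically zero, and put $w=Kf>0$. The metric $\widehat g=w^{-4}g$ has $\widehat Q=2w^7f$, hence $\widehat R>0$ by Lemma \ref{lemR}. Lemma \ref{lemcoer} for $\widehat g$ and \eqref{cov} give
\begin{equation}\label{picone}
E(u)+\int_M\frac fwu^2d\mu\ge c_0\int_M\big|\widehat D^2(u/w)\big|_{\widehat g}^2\,d\widehat\mu\qquad\text{for }u\in H^2(M).
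\end{equation}
The first assertion of the next lemma is condition NN of \cite{HY1}.

\begin{lemma}\label{lemlor}
Let $g\in\cM$. Then $E(u)\ge0$ for every $u\in H^2(M)$ which has a zero. Moreover, if $E(v_0)<0$, $E(v_1)\le0$ and $E(v_2)\le0$, then
\begin{equation}\label{lor}
|E(v_0)|\,|E(v_1,v_2)|\le2|E(v_0,v_1)|\,|E(v_0,v_2)| .
\end{equation}
\end{lemma}

\begin{proof}
If $u(p)=0$, take $f=f_\varepsilon$ in \eqref{picone}. By \eqref{KH}, \eqref{feps} and \eqref{morrey}, the integral on the left tends to $0$ with $\varepsilon$. So $E(u)\geq0$.

Every two dimensional subspace of $H^2(M)$ contains a nonzero function with a zero, so $E$ is not negative definite on it. Hence $E\ge0$ on the $E$-orthogonal complement of $v_0$. Normalize $E(v_0)=-1$ and write $v_i=s_iv_0+v_i'$ with $E(v_0,v_i')=0$. Then $|s_i|=|E(v_0,v_i)|$ and $E(v_i')\le s_i^2$. The Cauchy--Schwarz inequality gives $|E(v_1,v_2)|\le|s_1s_2|+|E(v_1',v_2')|\le2|s_1s_2|$.
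\end{proof}

For $\delta>0$ let
\[
\cM(\delta)=\{g\in\cM:\ \mu(M)=1,\ F(g)\le-\delta\}.
\]

\begin{proposition}\label{propest}
There is a constant $C$, depending only on $\delta$, such that every $g\in\cM(\delta)$ satisfies
\begin{gather}
C^{-1}\le\lambda_1(L)\le C,\qquad C^{-1}\le K1\le C,\label{estw}\\
\int_M|Rc|^2d\mu\le C,\label{estRc}\\
\|\varphi\|_5\le C(\|\nabla\varphi\|_2+\|\varphi\|_2)\qquad\text{for all }\varphi\in H^1(M).\label{estS}
\end{gather}
\end{proposition}

\begin{proof}
We have $E(1)\le-\delta$ and $E(K_p)=-K(p,p)\le0$. So \eqref{lor} with $(v_0,v_1,v_2)=(1,K_p,K_q)$ gives $K(p,q)\le2/\delta$. Let $w=K1$. Then $0<w\le2/\delta$, $Pw=-1$, and $j(w)>0$ by Lemma \ref{lemR}.

Let
\[
y=\inf\Big\{\int_M(8|\nabla\varphi|^2+R\varphi^2)d\mu:\ \|\varphi\|_5=1\Big\}>0 .
\]
The exponent is subcritical, so $y$ is achieved by a smooth positive $\varphi$, and $L\varphi=y\varphi^4$. By Jensen's inequality and \eqref{ineqb},
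\[
1\le\int_M\varphi^{-1}d\mu=-E(w,\varphi^{-1})\le\frac{y^2}{24}\int_Mw\varphi^5d\mu\le\frac{y^2}{12\delta}.
\]
Therefore
\begin{equation}\label{esty}
\lambda_1(L)\ge y\ge\sqrt{12\delta}.
\end{equation}
By \eqref{KH} and Jensen's inequality again,
\[
\frac2\delta\ge\int_Mw\,d\mu\ge\frac1{256\pi^2}\Big(\int_M\int_MG_L\,d\mu\,d\mu\Big)^{-1}\ge\frac{\lambda_1(L)}{256\pi^2}.
\]
Since $E(w)=-\int_Mw\,d\mu$ and $E(w,1)=-1$, inequality \eqref{lor} with $(v_0,v_1,v_2)=(w,1,K_p)$ gives $\int_Mw\,d\mu\le2w(p)$ for every $p$. This proves \eqref{estw}.

Let $\widehat g=w^{-4}g$ and $v=w^{-1}$, so that $g=v^{-4}\widehat g$. We apply \eqref{ineqa} with $u=w$ and $\varphi$ a positive first eigenfunction of $L$, and \eqref{picone} with $u=f=1$. In view of \eqref{Rj} and \eqref{estw}, we get
\[
\int_M\widehat R^2d\widehat\mu\le C,\qquad\int_M|\widehat D^2v|_{\widehat g}^2\,d\widehat\mu\le C .
\]
In the next two formulas derivatives and norms are those of $\widehat g$. Integrating $\dv(v^{-1}|\nabla v|^2\nabla v)$ gives
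\[
\int_M\frac{|\nabla v|^4}{v^2}d\widehat\mu=\int_M\frac{|\nabla v|^2\Delta v+2D^2v(\nabla v,\nabla v)}vd\widehat\mu\le4\int_M\frac{|\nabla v|^2}v|D^2v|\,d\widehat\mu ,
\]
so the left side is at most $C$. By \eqref{Rj} with background metric $\widehat g$,
\[
\int_MR_g^2\,d\mu=64\int_M\Big(\Delta v-\frac{2|\nabla v|^2}v+\frac18\widehat Rv\Big)^2d\widehat\mu\le C .
\]
As $F(g)<0$, this implies \eqref{estRc}. Finally, for any $\varphi\in H^1(M)$,
\[
y\|\varphi\|_5^2\le8\|\nabla\varphi\|_2^2+\|R\|_2\|\varphi\|_4^2\le8\|\nabla\varphi\|_2^2+C\|\varphi\|_5^{5/3}\|\varphi\|_2^{1/3},
\]
and \eqref{estS} follows from \eqref{esty} and Young's inequality.
\end{proof}

\begin{corollary}\label{corclosed}
In the space of smooth metrics on $M$, the set $\cM$ is open and $\cM(\delta)$ is closed.
\end{corollary}

\begin{proof}
Openness is clear. Let $g_i\in\cM(\delta)$ converge smoothly to a metric $g$. By \eqref{estw}, $\lambda_1(L_g)>0$, and the solutions of $P_{g_i}w_i=-1$ satisfy $C^{-1}\le w_i\le C$. By elliptic estimates a subsequence converges smoothly to $w>0$ with $P_gw=-1$. So $w^{-4}g$ has positive $Q$ curvature.
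\end{proof}

\begin{corollary}\label{corsup}
Let $g\in\cM(\delta)$. There is a constant $C=C(\delta)$ such that $\mu(B_1(p))\ge C^{-1}$ for all $p$, and for every smooth tensor field $T$,
\begin{equation}\label{sup}
\|T\|_\infty\le C\|T\|_2^{1/6}\big(\|D^2T\|_2+\|T\|_2\big)^{5/6}.
\end{equation}
\end{corollary}

\begin{proof}
Let $f\ge0$ be a nonzero Lipschitz function, $N=\|\nabla f\|_5+\|f\|_5$ and $m(s)=\mu(\{f>s\})$. Applying \eqref{estS} to $(f-s)_+$ and using H\"older's inequality, we get
\[
(t-s)m(t)^{1/5}\le CNm(s)^{3/10}\qquad\text{for }t>s>0 .
\]
Stampacchia's iteration gives $\sup f\le s+CNm(s)^{1/10}\le s+CN\|f\|_2^{1/5}s^{-1/5}$. With $s=\|f\|_2^{1/6}N^{5/6}$ we obtain
\[
\sup f\le C\|f\|_2^{1/6}N^{5/6}.
\]
The choice $f=(1-d(p,\cdot))_+$ gives the volume bound. For $f=|T|$, we apply \eqref{estS} to $|T|$ and $|DT|$ and use $\|DT\|_2^2\le\sqrt3\|T\|_2\|D^2T\|_2$. This gives $N\le C(\|D^2T\|_2+\|T\|_2)$, and \eqref{sup} follows.
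\end{proof}

\section{Critical metrics of the total $Q$ curvature}\label{sec4}

By \eqref{GZk} in the appendix, every metric satisfies
\begin{equation}\label{SZ}
\int_M\langle\cS,Z\rangle d\mu=\int_M\Big(|DZ|^2-\frac3{64}|\nabla R|^2+\frac{37}{96}R|Z|^2+4\tr Z^3\Big)d\mu .
\end{equation}
We will also use the algebraic inequality $|\tr Z^3|\le|Z|^3/\sqrt6$ for traceless symmetric $3\times3$ matrices.

\begin{proposition}\label{proprig}
If $R>0$ and $Q$ is a nonnegative constant, then
\[
\int_M\langle\cS,Z\rangle d\mu\ge\frac1{96}\int_MR|Z|^2d\mu .
\]
\end{proposition}

Theorem \ref{thm3} is a consequence. A critical metric has $\cS=0$, and taking the trace shows that $Q$ is constant. So $Z=0$, which in dimension three means constant sectional curvature.

\begin{proof}
Put $\sigma=R^2-\frac{96}5Q$. Then \eqref{QJ} becomes
\begin{equation}\label{eqR}
-\Delta R=8|Z|^2-\frac5{24}\sigma .
\end{equation}
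At a minimum point of $R$ this gives $\sigma\ge0$. That point is also a minimum point of $\sigma$, so $0\le\sigma\le R^2$ on $M$. We multiply \eqref{eqR} by $\sigma/R$ and integrate. Since $\nabla(\sigma/R)=(1+\frac{96}5QR^{-2})\nabla R$, we obtain
\[
\int_M|\nabla R|^2d\mu\le\int_M\frac\sigma R\Big(8|Z|^2-\frac5{24}\sigma\Big)d\mu .
\]
Multiplying by $|Z|^2/R$ instead, we obtain
\begin{align*}
\int_M\frac{|Z|^2}R\Big(8|Z|^2-\frac5{24}\sigma\Big)d\mu
&=\int_M\Big(\frac{\nabla|Z|^2\cdot\nabla R}R-\frac{|Z|^2|\nabla R|^2}{R^2}\Big)d\mu\\
&\le\int_M|DZ|^2d\mu .
\end{align*}
Let $z=|Z|/R$ and $s=\sigma/R^2\in[0,1]$. These two inequalities and \eqref{SZ} give $\int_M\langle\cS,Z\rangle d\mu\ge\int_MR^3\Psi\,d\mu$, where
\begin{align*}
\Psi&=8z^4-\frac7{12}sz^2+\frac5{512}s^2+\frac{37}{96}z^2-\frac4{\sqrt6}z^3\\
&=\Big(2z^2-\frac3{32}s\Big)^2+z^2\Big(2z-\frac1{\sqrt6}\Big)^2+\frac{s^2}{1024}+\frac5{24}(1-s)z^2+\frac{z^2}{96}.
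\end{align*}
Thus $\Psi\ge z^2/96$.
\end{proof}

If $M$ is a spherical space form, all round metrics of unit volume on $M$ have the same scalar curvature and the same value of $F$, namely
\[
R_*=6\Big(\frac{2\pi^2}{|\pi_1(M)|}\Big)^{2/3},\qquad F_*=-\frac5{192}R_*^2 .
\]

\begin{lemma}\label{lemloj}
Let $M$ be a spherical space form. There are $\varepsilon_0,C>0$ such that every metric of unit volume with $|Z|+|R-R_*|\le\varepsilon_0$ satisfies
\[
F(g)-F_*\le C\|\cS\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $r=R-\overline R$, so $|r|\leq2\varepsilon_0$. Since $\tr\cS=(Q-\overline Q)/4$,
\[
\int_M\langle\cS,rg\rangle d\mu=\int_M\Big(\frac1{16}|\nabla R|^2-\frac12r|Z|^2+\frac5{384}(R+\overline R)r^2\Big)d\mu .
\]
We add \eqref{SZ} and note that $\frac1{16}>\frac3{64}$. For small $\varepsilon_0$ we get
\[
\int_M\langle\cS,Z+rg\rangle d\mu\ge c\|Z+rg\|_2^2,
\]
and hence $\|Z\|_2\le C\|\cS\|_2$. On the other hand,
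\[
F(g)-F_*\le\|Z\|_2^2+\frac5{192}\big(R_*^2-\overline R^2\big).
\]
So it is enough to prove
\begin{equation}\label{Rstar}
R_*^2\le\overline R^2+12\|Z\|_2^2 .
\end{equation}
We may assume $R>0$ and $|Z|\le R/10$, so that $Rc>0$. By \cite{H1}, the normalized Ricci flow $\partial_\tau g=-2Z-\frac23rg$ converges to a round metric of unit volume, and $\max(|Z|/R)$ does not increase along it (\cite[section 10]{H1}). Along this flow,
\[
\frac{d\overline R}{d\tau}=2\|Z\|_2^2-\frac13\|r\|_2^2 .
\]
By \eqref{trGk} and \eqref{GZk} with $\kappa=\frac13$, and because $\frac8{10\sqrt6}<\frac13$,
\[
\frac d{d\tau}\|Z\|_2^2=-\int_M\Big(2|DZ|^2+\frac13(R+\overline R)|Z|^2+8\tr Z^3\Big)d\mu\le-\frac{\overline R}3\|Z\|_2^2 .
\]
Hence $\overline R^2+12\|Z\|_2^2$ is nonincreasing. Its limit is $R_*^2$, and \eqref{Rstar} follows.
\end{proof}

\section{Long time existence and convergence of the flow}\label{sec5}

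Every smooth initial metric has a unique maximal solution of \eqref{flow} (see the appendix). The volume is constant along it, and
\begin{equation}\label{mono}
\frac d{dt}F(g(t))=-\|\cS\|_2^2 .
\end{equation}
If $g_0\in\cM(\delta)$, then by \eqref{mono} and Corollary \ref{corclosed} the set of times with $g(t)\in\cM$ is open and closed. So $g(t)\in\cM(\delta)$ as long as the solution exists, and the estimates of section \ref{sec3} hold uniformly in $t$. In particular $\overline Q=-2F$ is bounded.

We need the interpolation inequalities of \cite[section 12]{H1}: for $0<i\le m$,
\begin{equation}\label{interp}
\begin{split}
\|D^iT\|_{2m/i}&\le C\|T\|_\infty^{1-i/m}\|D^mT\|_2^{i/m},\\
\|D^iT\|_2&\le C\|T\|_2^{1-i/m}\|D^mT\|_2^{i/m},
\end{split}
\end{equation}
with constants independent of the metric.

We also use the following standard fact (see \cite[sections 14 and 17]{H1}). Suppose $\int_I\|D^k\partial_tg\|_\infty dt<\infty$ for all $k$, on an interval $I$ starting at $0$. Then the metrics $g(t)$, $t\in I$, are uniformly equivalent, and in the norms of a fixed metric
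\begin{equation}\label{cauchy}
\|g(t_2)-g(t_1)\|_{C^k}\le C_k\sum_{i\le k}\int_{t_1}^{t_2}\|D^i\partial_tg\|_\infty dt .
\end{equation}
The constants depend only on bounds for $g(0)$ and for the integrals over $I$.

\begin{lemma}\label{lemder}
Let $\mathcal D\subset\cM(\delta)$ be compact. For $g_0\in\mathcal D$ the solution exists on $[0,\infty)$, and
\begin{equation}\label{Ck}
\|D^kRc\|_\infty\le C_k\qquad\text{for all }k\ge0,
\end{equation}
with $C_k$ independent of $t$ and $g_0$. The map $(g_0,t)\mapsto g(t)$ is continuous on $\mathcal D\times[0,\infty)$.
\end{lemma}

\begin{proof}
Let $\Theta_l^m$ denote any linear combination of contractions $D^{i_1}Rc*\cdots*D^{i_l}Rc$ with $i_1+\cdots+i_l=m$. In dimension three the full curvature tensor is of the form $\Theta_1^0$. By \eqref{evol} and commutation of derivatives,
\begin{align*}
\partial_tD^kR&=-\frac1{16}\Delta^2D^kR-\frac{\overline Q}{12}D^kR+\Theta_2^{k+2}+\Theta_3^k,\\
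\partial_tD^kRc&=-\frac12\Delta^2D^kRc+g*D^{k+4}R+\Theta_2^{k+2}+\Theta_3^k .
\end{align*}
Put $A=\|Rc\|_\infty$, $X_i=\|D^iRc\|_2$ and $X=X_{k+2}$. By H\"older's inequality and \eqref{interp},
\[
\|\Theta_2^{k+2}\|_2\le CAX,\qquad\|\Theta_3^k\|_2\le CA^2X_k .
\]
For $T=D^kR$ or $D^kRc$ we have $\int_M\langle\Delta^2T,T\rangle d\mu=\|D^2T\|_2^2+\int_MT*\Theta_2^{k+2}d\mu$. The time derivatives of the inner product and of $d\mu$ contribute $\cS*T*T$, which has the form $T*(\Theta_2^{k+2}+\Theta_3^k+\overline Q\,T)$. Integrating the term with $D^{k+4}R$ by parts twice, we get
\begin{align*}
\frac d{dt}\|D^kR\|_2^2&\le-\frac18\|D^{k+2}R\|_2^2+CAXX_k+C(1+A^2)X_k^2,\\
\frac d{dt}X_k^2&\le-X^2+CX\|D^{k+2}R\|_2+CAXX_k+C(1+A^2)X_k^2 .
\end{align*}
Hence for a large constant $\Lambda=\Lambda(k)$, the quantity $e_k=X_k^2+\Lambda\|D^kR\|_2^2$ satisfies
\[
e_k'+e_k\le-\frac12X^2+C(1+A^2)X_k^2 .
\]
By \eqref{estRc}, $X_0\le C$. So \eqref{interp} and \eqref{sup} give
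\[
X_k\le C(1+X)^{\frac k{k+2}},\qquad A\le C(1+X_2)^{\frac56}\le C(1+X)^{\frac5{3(k+2)}} .
\]
It follows that $(1+A^2)X_k^2\le C(1+X)^{2-\frac2{3(k+2)}}$. The exponent is less than $2$, so $e_k'+e_k\le C$ and $e_k(t)\le e_k(0)+C$. This holds for every $k$, and \eqref{sup} now gives \eqref{Ck}.

Thus all covariant derivatives of $\cS$ are uniformly bounded. By \eqref{cauchy} the solution has a smooth limit metric at any finite time, so it exists on $[0,\infty)$. Also, for each finite $T$, the solutions with $g_0\in\mathcal D$ are uniformly equivalent and bounded in $C^\infty(M\times[0,T])$. Continuous dependence follows from the Arzel\`a--Ascoli theorem and uniqueness.
\end{proof}

\begin{theorem}\label{thmconv}
Let $\mathcal D\subset\cM(\delta)$ be compact. For every $g_0\in\mathcal D$ the solution converges to a round metric $g(\infty)$, and
\[
\|g(t)-g(\infty)\|_{C^k}\le C_ke^{-ct},
\]
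with $C_k$ and $c>0$ independent of $g_0\in\mathcal D$.
\end{theorem}

\begin{proof}
Let $\mathcal V$ be the set of metrics in $\cM(\delta)$ which satisfy \eqref{Ck}. They have unit volume, and by Corollary \ref{corsup} their unit balls have volume bounded below. So their diameters are bounded above, and their injectivity radii are bounded below by \cite{CGT}. By the Cheeger--Gromov compactness theorem (see \cite{H2}), every sequence in $\mathcal V$ has a subsequence which converges smoothly after pulling back by diffeomorphisms of $M$. The limit is in $\cM(\delta)$ by Corollary \ref{corclosed}.

Fix $g_0\in\mathcal D$. By \eqref{estRc}, $F(g(t))$ is bounded below. So by \eqref{mono}, $\|\cS\|_2\to0$ along some sequence $t_i\to\infty$. A limit of $g(t_i)$ modulo diffeomorphisms lies in $\cM(\delta)$ and has $\cS=0$. Its $Q$ curvature is a positive constant, so it is round by Lemma \ref{lemR} and Theorem \ref{thm3}. Therefore $M$ is a spherical space form and
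\begin{equation}\label{limF}
F(g(t))\downarrow F_* .
\end{equation}
This applies to every initial metric in $\cM(\delta)$. Hence $F\ge F_*$ on $\cM(\delta)$. If equality holds at some metric, then $F$ is constant along its flow, so $\cS=0$ and the metric is round. By the compactness of $\mathcal V$ modulo diffeomorphisms, there is therefore $\eta>0$ such that Lemma \ref{lemloj} applies to every $g\in\mathcal V$ with $F(g)<F_*+\eta$.

The sets $\{g_0\in\mathcal D:F(g(T))<F_*+\eta\}$ are open in $\mathcal D$, increase with $T$, and cover $\mathcal D$ by \eqref{limF}. So one of them equals $\mathcal D$. For $t\ge T$, \eqref{mono} and Lemma \ref{lemloj} give $(F-F_*)'\le-c(F-F_*)$. Consequently, uniformly on $\mathcal D$,
\[
\int_t^\infty\|\cS\|_2^2\,d\tau=F(g(t))-F_*\le Ce^{-ct}.
\]
By \eqref{sup}, \eqref{interp} and \eqref{Ck}, $\|D^k\cS\|_\infty\le C\|D^k\cS\|_2^{1/6}\le C\|\cS\|_2^{1/12}$. Hence
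\[
\int_t^\infty\|D^k\cS\|_\infty d\tau\le C\sum_{i\ge0}\Big(\int_{t+i}^{t+i+1}\|\cS\|_2^2\,d\tau\Big)^{1/24}\le Ce^{-ct/24}.
\]
Exponential convergence follows from \eqref{cauchy}. The limit lies in $\cM(\delta)$ and has $F=F_*$, so it is round.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By scaling we may assume $\mu(M)=1$. If $g_0\in\cM$ and $\int_MQ\,d\mu>0$, we apply Theorem \ref{thmconv}. By Proposition \ref{propconf} this includes the case $R>0$, $\int_MQ\,d\mu>0$. If $R>0$ and $\int_MQ\,d\mu=0$, then $g_0$ is not round, so $\cS\not\equiv0$ by Theorem \ref{thm3}. By \eqref{mono}, $g(t)\in\cM_1$ for small $t>0$, and we are in the previous case.
\end{proof}

\section{The space of metrics with positive scalar and $Q$ curvature}\label{sec6}

We do not claim that the flow preserves the pointwise conditions $R>0$ and $Q>0$. It stays in $\cM$, however, and these conditions can be restored by a canonical conformal change.

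\begin{proof}[Proof of Theorem \ref{thm2}]
The inclusion $\cM_1\subset\cM$ is Proposition \ref{propconf}, and the other inclusions are clear. For $g\in\cM$ and $0\le s\le1$ define
\[
w_g=\frac{K1}{\overline{K1}},\qquad u_s=1-s+sw_g,\qquad\Pi_s(g)=u_s^{-4}g .
\]
Since $P_g$ is elliptic and invertible, $\Pi$ is continuous on $\cM\times[0,1]$. We have $w_g>0$ and $Pw_g<0$, so Lemma \ref{lemR} gives $j(w_g)>0$ and $\Pi_1(\cM)\subset\cM_2$. If $g$ is round, then $w_g=1$ and $\Pi_s(g)=g$.

Clearly $\Pi_s$ preserves $\cM$. If $R>0$, then $j(u_s)>0$ by concavity of $j$. If $Q>0$, then $Pu_s<0$. If $\int_MQ\,d\mu>0$, then $E(1)$, $E(1,w_g)$ and $E(w_g)$ are all negative, so $E(u_s)<0$. Hence $\Pi_s$ also preserves $\cM_2$ and $\cM_1$.

For $g\in\cM_2$ and $0\le t\le\infty$, define $\Phi_t(g)\in\cM$ by scaling $g$ to unit volume, following \eqref{flow} for time $t$, and scaling back. After this scaling a compact subset of $\cM_2$ lies in some $\cM(\delta)$. By Lemma \ref{lemder} and Theorem \ref{thmconv}, $\Phi$ is continuous on compact subsets of the metrizable space $\cM_2\times[0,\infty]$, hence continuous. Each $\Phi_t$ fixes $\cR$ pointwise, and $\Phi_\infty(\cM_2)\subset\cR$.

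Now let $\mathcal N$ be any of $\cM_2,\cM_1,\cM$. For $g\in\mathcal N$ we follow in turn the three paths
\[
\Pi_s(g),\ s\in[0,1];\qquad\Pi_s(\Pi_1g),\ s\in[0,1];\qquad\Pi_1(\Phi_t(\Pi_1g)),\ t\in[0,\infty].
\]
They fit together, lie in $\mathcal N$, depend continuously on $g$, and end in $\cR$. They are constant if $g\in\cR$. This is a strong deformation retraction of $\mathcal N$ onto $\cR$. Finally $\cR$ is empty unless $M$ is a spherical space form, and then it is contractible by \cite{Ht,BK1,BK2}.
\end{proof}

\section{Appendix: Variation formulas and short time existence}

In dimension three
\[
R_{ikjl}Rc_{kl}=\frac32R\,Rc_{ij}-2Rc^2_{ij}+\Big(|Rc|^2-\frac12R^2\Big)g_{ij},
\]
where $Rc^2_{ij}=Rc_{ik}Rc_{jk}$. The gradients of $\int_M|Rc|^2d\mu$ and $\int_MR^2d\mu$ are (see \cite[chapter 4]{Be})
\begin{gather*}
-\Delta Rc_{ij}-2R_{ikjl}Rc_{kl}+(D^2R)_{ij}-\frac12\Delta R\,g_{ij}+\frac12|Rc|^2g_{ij},\\
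2(D^2R)_{ij}-2\Delta R\,g_{ij}-2R\,Rc_{ij}+\frac12R^2g_{ij}.
\end{gather*}
So the gradient of $\int_M(|Rc|^2-\kappa R^2)d\mu$ is
\begin{align*}
\cG_\kappa={}&-\Delta Rc+(1-2\kappa)D^2R+\Big(2\kappa-\frac12\Big)\Delta R\cdot g\\
&+4Rc^2+(2\kappa-3)R\cdot Rc+\Big(\Big(1-\frac\kappa2\Big)R^2-\frac32|Rc|^2\Big)g .
\end{align*}
It is divergence free by diffeomorphism invariance, and
\begin{equation}\label{trGk}
\tr\cG_\kappa=\Big(4\kappa-\frac32\Big)\Delta R-\frac12\big(|Rc|^2-\kappa R^2\big).
\end{equation}
Using $\dv Z=\frac16dR$ and $\langle Rc^2,Z\rangle=\tr Z^3+\frac23R|Z|^2$, we get
\begin{equation}\label{GZk}
\begin{split}
\int_M\langle\cG_\kappa,Z\rangle d\mu=\int_M\Big(&|DZ|^2-\frac{1-2\kappa}6|\nabla R|^2\\
&+\Big(2\kappa-\frac13\Big)R|Z|^2+4\tr Z^3\Big)d\mu .
\end{split}
\end{equation}
The choice $\kappa=\frac{23}{64}$ gives \eqref{defG}, $\tr\cG=Q/4$ and \eqref{SZ}.

If $\partial_tg=h$, then, with subscripts after the first two denoting covariant derivatives of $h$,
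\begin{align*}
\partial_tRc_{ij}&=\frac12\big(h_{ikjk}+h_{jkik}-(\tr h)_{ij}-\Delta h_{ij}\big),\\
\partial_tR&=h_{ijij}-\Delta\tr h-\langle Rc,h\rangle .
\end{align*}
Since $\dv\cG=0$, along \eqref{flow} these become
\begin{equation}\label{evol}
\begin{split}
\partial_tRc&=\frac12\Delta\cG+\frac18D^2Q+Rc*\cG,\\
\partial_tR&=\frac14\Delta Q+\langle Rc,\cG\rangle-\frac{\overline Q}{12}R .
\end{split}
\end{equation}

Equation \eqref{flow} differs from $\partial_tg=-\cG$ by a time dependent scaling and a change of the time variable. The latter equation belongs to the class treated in \cite[section 2]{Bo}. We recall the DeTurck argument. Fix a torsion free connection $\overline D$ and put
\[
W(g)^i=g^{ij}g^{ab}g^{kl}\overline D_a\overline D_b\overline D_kg_{lj}.
\]
Let $\xi=e_1$ be a unit covector, and let $h'$ be the restriction of a symmetric tensor $h$ to $\xi^\perp$. The principal symbol $\sigma_\xi$ of the linearization of $\cG+\mathcal L_{W(g)}g$ satisfies
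\[
\langle\sigma_\xi h,h\rangle=\frac12|h'|^2-\frac7{32}(\tr h')^2+2\sum_ih_{1i}^2\ge\frac1{16}|h|^2,
\]
because $(\tr h')^2\le2|h'|^2$. So $\partial_tg=-\cG-\mathcal L_{W(g)}g$ is a strongly parabolic quasilinear system, and it has a unique smooth solution for a short time. Pulling back by the flow of $W$ gives a solution of $\partial_tg=-\cG$.

Conversely, let $g(t)$ be any solution of $\partial_tg=-\cG$. The equation $\partial_t\phi=W(\phi_*g)\circ\phi$ with $\phi(0)=\mathrm{id}$ is also quasilinear and strongly parabolic: at $t=0$ the principal symbol of its right side is $V\mapsto-V-\langle\xi,V\rangle\xi$. It therefore has a short time solution by diffeomorphisms. Then $\phi_*g$ solves the modified system, so it is determined by $g(0)$, and $\phi$ is the flow of $W(\phi_*g)$. This proves uniqueness.

Finally, consider the Berger metric obtained from the unit $S^3$ by multiplying the length of the Hopf fibers by $\sqrt s$. Its Ricci eigenvalues are $2s,4-2s,4-2s$ and its volume is $2\pi^2\sqrt s$. Hence
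\[
\mu(M)^{1/3}F=(2\pi^2)^{4/3}s^{2/3}\Big(\frac{169}{16}s^2-\frac{41}2s+9\Big).
\]
The derivative vanishes at $s=1$ and $s=\frac{36}{169}$. By $U(2)$ invariance, $\cS$ is tangent to the family of rescaled Berger metrics of fixed volume. So $\cS=0$ when $s=\frac{36}{169}$. This is the stationary metric mentioned after Theorem \ref{thm1}; its sectional curvatures lie between $s$ and $4-3s$, and it has $Q<0$. Critical Berger metrics for quadratic functionals are discussed in \cite{GV2}.

\end{document}
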